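# Projective toroidal compactifications of period images

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the image of any period map with neat monodromy has a projective compactification whose points are nilpotent orbits modulo the monodromy group. There is no restriction on the dimension or the Hodge numbers. An ample line bundle is given by a multiple of the Griffiths bundle minus a boundary divisor. This extends Tai's projectivity theorem to non-Hermitian period domains and proves the projectivity conjecture of Deng and Tsimerman. It also proves the ampleness conjecture of Green, Griffiths and Robles after blowing up boundary strata.

## 1. Introduction

Let $U$ be a smooth connected quasi-projective variety carrying a polarized integral variation of Hodge structure with fibre $(V,Q)$. Let $\Gamma\subset\operatorname{Aut}(V,Q)$ be a neat subgroup containing the monodromy; it may be thin or arithmetic. Let $\Phi:U\to\Gamma\backslash D$ be the period map, and let $\wp$ be the closure of its image, with its reduced structure.

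Fix a smooth projective compactification $X_0$ of $U$ with simple normal crossing boundary. Schmid's theorem [Sc] attaches to each $x\in X_0$ a monodromy cone $\sigma_x$ and a nilpotent orbit $\exp(\mathbb C\sigma_x)F_x$ in the compact dual $\check D$. Let $\Sigma$ be a rational polyhedral subdivision of the cones $\sigma_x$, compatible with the inclusions between them. Put
$$\overline\wp_\Sigma=\big\{(\kappa,\exp(\mathbb C\kappa)F):\ x\in X_0,\ \kappa\in\Sigma,\ \kappa^\circ\subset\sigma_x^\circ,\ F\in\exp(\mathbb C\sigma_x)F_x\big\}\ \text{ modulo }\Gamma .$$
If $X\to X_0$ is a toroidal blow-up whose monodromy cones lie in cones of $\Sigma$, then $\Phi$ extends to a surjective map of sets $\Psi:X\to\overline\wp_\Sigma$. The problem, which goes back to Griffiths, is to make such a completion into a projective variety.

### Previous results

* For Hermitian $D$ and arithmetic $\Gamma$, this is the theory of toroidal compactifications. Projectivity is Tai's theorem [AMRT, Ch. IV].
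* If the cones form a $\Gamma$-compatible weak fan, then $\overline\wp_\Sigma$ is a compact algebraic space, by Kato–Usui, Kato–Nakayama–Usui and Usui [KU, KNU, Us]. Deng [De] and Chen [Ch] treated the first two non-Hermitian two-parameter examples. Deng and Robles [DR] constructed weak fans whenever $\dim U=2$.
* In any dimension, Deng and Tsimerman [DT] completed the Stein factorization of $\Phi$ to an algebraic space that records nilpotent orbits up to finite ambiguity. They conjectured that it can be chosen projective [DT, Conjecture 2.12], and checked this in examples.
* Let $\Lambda=\bigotimes_p\det\mathcal F^p$ be the extended Griffiths bundle, and let $Z_j$ be the boundary components. Green, Griffiths and Robles conjectured that some $m\Lambda-\sum a_jZ_j$ is ample under a local Torelli hypothesis [GGR3, Conjecture 3.29], and treated surfaces [GGR2]. Deng and Robles asked whether their completion is the Proj of such a bundle. See [MZ] for one-dimensional images.
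* The space $\wp$ is quasi-projective [BBT]. It has a projective Baily–Borel compactification [BFMT], which forgets the extension data of the limit mixed Hodge structures.

### New results

**Theorem A.** *There are a subdivision $\Sigma$, a composition $X\to X_0$ of blow-ups of closed boundary strata, and integers $a_j\ge0$, one for each component $Z_j$ of $X\setminus U$, with the following properties.*

1. *The set $\overline\wp_\Sigma$ is naturally a reduced compact complex space containing $\wp$ as a dense open subspace, and $\Psi:X\to\overline\wp_\Sigma$ is holomorphic.*
2. *$\Lambda$ and $\sum a_jZ_j$ are the pull-backs of a line bundle $\overline\Lambda$ and of an effective Cartier divisor $\overline Z$ with support $\overline\wp_\Sigma\setminus\wp$.*
3. *$m\overline\Lambda-\overline Z$ is ample for all $m\gg0$. In particular, $\overline\wp_\Sigma$ is a projective variety.*

*One can choose $\Sigma$ to refine any prescribed finite rational subdivisions of the monodromy cones.*

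**Corollary B.** *Let $X\to\overline Y\to\overline\wp_\Sigma$ be the Stein factorization. For $m\gg0$, the bundle $m\Lambda-\sum a_jZ_j$ is semiample and $\overline Y$ is the Proj of its section ring. Moreover, $\overline Y$ is the blow-up of the Baily–Borel model $\operatorname{Proj}\bigoplus_kH^0(X,k\Lambda)$ along an ideal cosupported on the image of the boundary.*

The space $\overline Y$ is the Deng–Tsimerman completion attached to $\Sigma$, so their conjecture holds. For this $\Sigma$ and after Stein factorization, the question of Deng and Robles has a positive answer in every dimension.

**Corollary C.** *Suppose that the logarithmic Higgs field is injective on every fibre of the logarithmic tangent bundle of $X_0$. Then there are integers $a_j'\ge0$ such that $m\Lambda-\sum a'_jZ_j$ is ample on $X$ for all $m\gg0$.*

Part (1) of Theorem A is new for $\dim U\ge3$: it completes $\wp$ itself, with no finite ambiguity. We do not prove that $\Sigma$ is a weak fan. We prove and use that condition only for nilpotent orbits that occur in the family (Lemma 5.1).

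### Method and credits

Tai's theorem starts from an invariant concave piecewise linear function on a homogeneous cone. No such ambient cone is available here. Our main step, Theorem 4.1, constructs a substitute directly on the complex of monodromy cones. It rests on a monotonicity property of Hodge norms, which yields a Hodge-theoretic analogue of the Schur complement.

Several other ingredients are adapted from earlier work, and we prove the forms we need. The polynomial of §2 and its factorization come from the asymptotics of the Hodge metric [CKS, GGLR]. Section 3 is a variant of the monodromy complexes of [DT]. The use of Siegel sets follows [DR], and the charts follow [KU]. Lemmas 6.1 and 6.2 are versions of the theta formula and the rigidity of higher extension data in [GGR1, GGR3].

**Conventions.** Cones denoted $\sigma,\tau,\rho,\kappa$ are rational polyhedral. We write $\sigma^\circ$, $A_\sigma$ and $\mathbb C\sigma$ for the relative interior, real span and complex span. Monodromy weight filtrations are centred at $0$, with the usual shift understood. A homogeneous function has degree one. A concave homogeneous function is *strictly concave* if it is affine only on segments contained in rays.

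## 2. Hodge cones

A *Hodge cone* consists of a lattice $V$ and a cone $\sigma\subset\operatorname{End}V_{\mathbb R}$ of commuting nilpotent operators. We require $V_{\mathbb R}$ to be a direct sum of $\sigma$-stable subspaces, on each of which $\sigma$ generates a polarized nilpotent orbit of some weight. The polarization and the filtration $F$ must exist, but are not part of the data. We use the following standard facts [CK, CKS].

* All $N\in\sigma^\circ$ have the same weight filtration $W(\sigma)$, and they polarize the mixed Hodge structure $(W(\sigma),F)$.
* Every subcone $\tau\subset\sigma$ is a Hodge cone. So is the image $\sigma/\tau$ of $\sigma$ in $\operatorname{End}\operatorname{Gr}^{W(\tau)}V_{\mathbb R}$.
* $W(\sigma)$ is the weight filtration of any $N\in\sigma^\circ$ relative to $W(\tau)$.

Put $H=\operatorname{Gr}^{W(\sigma)}V$, with grading operator $Y$. It carries a split polarized mixed Hodge structure, whose Hodge filtration we again call $F$. Let $\mathfrak g=\bigoplus\mathfrak g^{a,b}$ be the Lie algebra of its polarization. By strictness, $A_\sigma$ embeds in $\mathfrak g^{-1,-1}$. For an endomorphism $N$ of $H$ of degree $-2$, define
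$$P_\sigma(N)=\pm\prod_{k\ge1}\det\big(N^k:H_k\to H_{-k}\big)^k .$$
The determinants use integral bases, and the sign makes $P_\sigma$ positive on $\sigma^\circ$. The degree $d(\sigma)=\frac12\operatorname{tr}Y^2$ is the *level* of $\sigma$.

Let $C_\sigma$ be the component of $\{P_\sigma\ne0\}\subset A_\sigma$ containing $\sigma^\circ$. For $q\in C_\sigma$, set
$$M_q=d\log P_\sigma(q).$$
By continuity, $q$ polarizes $H$. So $e^{iq}F$ is a polarized Hodge structure [CKS, Lemma 3.12].

Let $\zeta$ be an element of $\mathbb C\sigma$, or an element of $\mathfrak g^{-1,0}$ commuting with $\sigma$. Write $|\zeta|_q$ for the Hodge norm of its $(-1,1)$-component at $e^{iq}F$. Since $e^{iq}$ fixes $\zeta$, this norm is nonzero when $\zeta\neq0$.

**Lemma 2.1.** *Let $X\in A_\sigma$, and let $\xi\in\mathfrak g^{-1,0}$ commute with $\sigma$.*

(a) *On $C_\sigma$ we have $\partial_X^2\log P_\sigma(q)=-4|X|_q^2$ and $M_q(i[\xi,\bar\xi])=2|\xi|_q^2$.*

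(b) *If $q\in\sigma^\circ$ and $p\in\sigma$, then $|X|_{q+p}\le|X|_q$ and $|\xi|_{q+p}\le|\xi|_q$.*

(c) *$C_\sigma$ is convex and contains no affine line. For $q\in\sigma^\circ$ and $0\ne p\in\sigma$, the function $P_\sigma(q+tp)$, $t\ge0$, increases to infinity.*

*Proof.* (a) Complete $q,Y$ to an $\mathfrak{sl}_2$-triple with $[q^+,q]=Y$. Every endomorphism of degree $-2$ has the form $[B,q]$ with $B$ of degree $0$. Differentiating $P_\sigma(e^{tB}qe^{-tB})$ gives
$$M_q([B,q])=-\operatorname{tr}(YB)=\operatorname{tr}(q^+[B,q]).$$
Thus $M_q=\operatorname{tr}(q^+\,\cdot\,)$.

Put $X_1=[q^+,X]$ and $X_2=\frac12[q^+,X_1]$. Then $[q,X_2]=X_1$ and $[q,X_1]=2X$. The derivative of $q^+$ in the direction $X$ is therefore $X_2$, and
$$\partial_X^2\log P_\sigma=\operatorname{tr}(X_2X)=-\tfrac12\operatorname{tr}X_1^2.$$
At $e^{iq}F$, the element $\omega=e^{-i\operatorname{ad}q}X_2=X_2-iX_1-X$ has type $(-1,1)$ and is congruent to $-4X$ modulo $e^{iq}F^0$. Hence
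$$16|X|_q^2=\operatorname{tr}(\omega\bar\omega)=-4\operatorname{tr}(X_2X).$$
Likewise, $\omega'=[q^+,\xi]-i\xi$ has type $(-1,1)$ and is congruent to $-2i\xi$. Hence
$$4|\xi|_q^2=\operatorname{tr}(\omega'\bar\omega')=2\operatorname{tr}(q^+\,i[\xi,\bar\xi]).$$

(b) The map $z\mapsto e^zF$ is a variation of Hodge structure on the tube $A_\sigma+iC_\sigma$. Each $\zeta\in\{X,\xi\}$ is a flat section of $\mathcal F^{-1}\mathfrak g$. Its class in $\mathcal F^{-1}/\mathcal F^0$ is holomorphic and killed by the Higgs field. By Griffiths' curvature formula, the logarithm of its norm is plurisubharmonic.

This function is invariant under real translations, so $\log|\zeta|_q$ is convex in $q$. By (a), $|\zeta|^2_{q+tp}$ is rational in $t$, so its logarithm is $O(\log t)$. A convex function of sublinear growth on $[0,\infty)$ is nonincreasing.

(c) By (a), on a segment in $C_\sigma$ the function $P_\sigma$ is at least its minimum at the endpoints. So the set of pairs of points joined by a segment in $C_\sigma$ is open and closed in $C_\sigma\times C_\sigma$, and $C_\sigma$ is convex. A positive polynomial on a half-line whose logarithm has negative second derivative increases to infinity. This gives the remaining assertions. ∎

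**Lemma 2.2.** *For a subcone $\tau\subset\sigma$ we have $d(\sigma)=d(\tau)+d(\sigma/\tau)$. There is a positive multiple $R_{\sigma,\tau}$ of $P_{\sigma/\tau}$, viewed as a polynomial on $A_\sigma$, such that*
$$P_\sigma(N+tp)=t^{d(\tau)}P_\tau(p)R_{\sigma,\tau}(N)+O(t^{d(\tau)-1})\qquad(N\in A_\sigma,\ p\in A_\tau).$$

*Proof.* It suffices to treat $N\in\sigma^\circ$ and $p\in\tau^\circ$. Split the filtration that $W(\tau)$ induces on $H$. This gives $H_{\mathbb R}=\bigoplus H_{a,b}$, where $H_{a,b}\cong\operatorname{Gr}^{W(\sigma)}_{a+b}\operatorname{Gr}_a^{W(\tau)}V_{\mathbb R}$. Let $Y',Y''$ be the two grading operators.

Let $p_0$ and $N_0$ be the components of $p$ and $N$ of bidegrees $(-2,0)$ and $(0,-2)$. They commute. By the relative weight property, they satisfy hard Lefschetz for $Y'$ and $Y''$ respectively, so they generate commuting $\mathfrak{sl}_2$-triples. In particular $\operatorname{tr}(Y'Y'')=0$, which gives the formula for the levels.

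Conjugating by $t^{Y'/2}$ gives
$$P_\sigma(N+tp)=t^{d(\tau)}P_\sigma\big(p_0+N_0+O(t^{-1/2})\big).$$
Since $(p_0+N_0)^+=p_0^++N_0^+$, we have
$$d\log P_\sigma(p_0+N_0)=\operatorname{tr}(p_0^+dp_0)+\operatorname{tr}(N_0^+dN_0)=d\log P_\tau(p)+d\log P_{\sigma/\tau}(N).$$
Integrating proves the lemma. ∎

In particular, $d(\tau)=d(\sigma)$ if and only if $\sigma/\tau=0$. In that case $W(\tau)=W(\sigma)$, and $P_\tau$ is the restriction of $P_\sigma$. Also,
$$\lim_{t\to\infty}M_{q+tp}=d\log R_{\sigma,\tau}(q)\qquad(p\in\tau^\circ,\ R_{\sigma,\tau}(q)\ne0).\tag{2.1}$$

The next function plays the role of the Schur complement $a-b^2/c$ of a positive definite $2\times2$ matrix.

**Lemma 2.3.** *Let $\tau$ be a face of $\sigma$ of level $k>0$. Then*
$$s_{\sigma,\tau}=(P_\sigma/R_{\sigma,\tau})^{1/k}$$
*extends from $\sigma^\circ$ to a continuous concave homogeneous function on $\sigma$. It equals $P_\tau^{1/k}$ on $\tau$, and restricts to $s_{\rho,\tau}$ on each face $\rho\supset\tau$. It is unchanged when $\tau$ is replaced by a larger face of level $k$.*

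*Proof.* By Lemma 2.1(a) and Lemma 2.2, for $p\in\tau^\circ$,
$$k\,\partial_X^2\log s_{\sigma,\tau}(q)=-4\Big(|X|_q^2-\lim_{t\to\infty}|X|^2_{q+tp}\Big).$$
This is nonpositive by Lemma 2.1(b). A positive, homogeneous, log-concave function is concave. A nonnegative concave function on the interior of a polyhedral cone extends continuously to the cone [Ro, Theorem 10.3].

Fix $N\in\sigma^\circ$. For $p\in\tau^\circ$, Lemma 2.2 gives $s_{\sigma,\tau}(p+\epsilon N)^k\to P_\tau(p)$ as $\epsilon\to0$. For $x\in\rho^\circ$, apply Lemma 2.2 to $\rho\subset\sigma$ and to $\rho/\tau\subset\sigma/\tau$. It shows that $s_{\sigma,\tau}(x+\epsilon N)^k$ tends to $c\,P_\rho(x)/R_{\rho,\tau}(x)$, with $c$ independent of $x$. Evaluating on $\tau$ gives $c=1$.

Finally, enlarging $\tau$ within its level can change the function only by a constant factor. Evaluating on $\tau$ shows that this factor is $1$. ∎

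## 3. Compatible subdivisions

An *arrow* $(V',\sigma')\to(V,\sigma)$ is an isomorphism of lattices carrying $\sigma'$ into $\sigma$. A *diagram* is a finite collection of Hodge cones and arrows.

The following is a case of Looijenga's Siegel property for convex cones [Lo].

**Lemma 3.1.** *Only finitely many linear isomorphisms $\gamma:A_{\sigma'}\to A_\sigma$ are induced by lattice isomorphisms $V'\to V$ and satisfy $\gamma\sigma'^\circ\cap\sigma^\circ\neq\emptyset$.*

*Proof.* Let $\mathcal M_\sigma$ be the set of linear forms that are integral on $A_\sigma\cap\operatorname{End}V$ and positive on $\overline C_\sigma\setminus0$. It is nonempty by Lemma 2.1(c). Evaluation on integral generators of $\sigma$ embeds it in some $\mathbb N^r$. By Dickson's lemma it has finitely many minimal elements. For $x\in\sigma^\circ$, the minimum of $m(x)$ over $m\in\mathcal M_\sigma$ is attained, and only at these elements.

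Any $\gamma$ as in the statement identifies the weight filtrations, and hence the polynomials $P$, the cones $C$ and the sets $\mathcal M$. Minimizing at a common interior point gives $m\circ\gamma=m'$ for one of finitely many pairs $(m,m')$. For each pair, $\gamma$ sends a fixed spanning set of lattice points in $C_{\sigma'}$ to lattice points of $C_\sigma$ on which $m$ is bounded. There are finitely many such points. ∎

**Proposition 3.2.** *The cones of any diagram have rational simplicial subdivisions for which every arrow is the inclusion of a subfan.*

*Proof.* We use induction on the largest dimension $n$ of a cone. The case $n=0$ is trivial.

Cut each $n$-dimensional cone into *chambers* by finitely many rational hyperplanes, so that the image of each lower-dimensional cone lies in one of the hyperplanes. A *tile* in $A_\sigma$ is the image of any chamber under a lattice isomorphism carrying its span onto $A_\sigma$. By Lemma 3.1, only finitely many tiles meet $\sigma^\circ$.

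Group the points of $\sigma^\circ$ that lie on no tile boundary according to the set of tiles containing them. Call the closures of these classes *atoms*. A map $\gamma$ as in Lemma 3.1 carries tiles to tiles. It therefore maps each atom of $\sigma'$ either onto an atom of $\sigma$ or to a set disjoint from $\sigma^\circ$. The atoms and these identifications form a finite groupoid.

Choose one atom in each isomorphism class. Cut it into convex cones by a finite arrangement of rational hyperplanes invariant under its automorphisms, and transport the result to the other atoms. Each $n$-dimensional cone is now a union of convex *pieces* with disjoint interiors. Arrows between $n$-dimensional cones map pieces onto pieces.

Form a new diagram with the following objects:

* the original cones of dimension less than $n$;
* the facets of the pieces;
* the pairwise intersections of the images of these objects inside each $n$-dimensional cone.

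Its arrows are the old arrows between lower-dimensional cones, the maps of facets induced by the old arrows, and the two inclusions of each intersection. Subdivide this diagram by induction. In each $n$-dimensional cone we obtain a fan on the union of the facets, containing the images of the lower-dimensional cones as subfans. Finally, in each piece, join the boundary fan to the sum of the primitive generators of that piece. ∎

Subdivide barycentrically twice and glue the cells along the arrows. The result is the cone $\mathcal T$ over a finite simplicial complex. Each cone of $\mathcal T$ is represented by a Hodge cone, and each face inclusion is induced by an arrow. We call such an object a *Hodge complex*. The cones of the diagram map to $\mathcal T$ compatibly with all arrows, and isomorphically on each cell.

## 4. Polarization functions

Let $\mathcal T$ be a Hodge complex. Write points as $x=\sum y_i\mathbf e_i$, where the $\mathbf e_i$ generate the rays. The *carrier* of $x$ is the cone containing $x$ in its relative interior.

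For $\sigma\neq0$, let $\operatorname{St}(\sigma)$ be the union of the cones $\sigma'\supset\sigma$ **of the same level as $\sigma$**. For $q\in\sigma^\circ$, the forms $d\log P_{\sigma'}(q)$ glue to a function $M_q$ on $\operatorname{St}(\sigma)$. It is linear on each cone, and nonnegative by Lemma 2.1(c).

Let $\mathcal A_\sigma$ be the closed convex cone of functions on $\operatorname{St}(\sigma)$ generated by
$$M_q-M_{q+p}\qquad(q\in\sigma^\circ,\ p\in\sigma).$$
It contains $M_q=2(M_q-M_{2q})$.

**Theorem 4.1.** *There is a continuous homogeneous function $\phi$ on $\mathcal T$ that is positive away from $0$, and is concave and rational piecewise linear on each cone. Its decomposition $\Sigma$ into cones of linearity has the following property. Let $0\ne\kappa\in\Sigma$, and let $\sigma\in\mathcal T$ satisfy $\kappa^\circ\subset\sigma^\circ$. Then there is a function*
$$M=\epsilon M_q+M'\qquad(\epsilon>0,\ q\in\sigma^\circ,\ M'\in\mathcal A_\sigma)\tag{4.1}$$
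*with $M=\phi$ on $\kappa$ and $M>\phi$ on $\operatorname{St}(\sigma)\setminus\kappa$.*

We first construct a function that need not be piecewise linear. Call a continuous homogeneous function $h$ *admissible at* $x\in\sigma^\circ$ if some $M\in\mathcal A_\sigma$ satisfies $M(x)=h(x)$ and $M\ge h$ near $x$ in $\operatorname{St}(\sigma)$.

**Proposition 4.2.** *There is a continuous homogeneous function $h$ on $\mathcal T$ that is strictly concave on every cone, and is positive and admissible at every nonzero point.*

*Proof.* We use induction on the largest level $d$. If $d=0$, then $\mathcal T=0$.

**Step 1: local functions.** Fix $1\le k\le d$. As $\tau\subset\sigma$ ranges over pairs in $\mathcal T$ with $d(\tau)=k$, the cones $\sigma/\tau$ form a diagram. Its arrows come from enlarging $\sigma$ or $\tau$. Its Hodge complex $\mathcal T_k$ has levels at most $d-k$, so it carries a function as in the proposition.

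Pull this function back to a function $\theta_\tau$ on the union of the cones containing $\tau$. It is unchanged when $\tau$ is enlarged within level $k$. It vanishes at $x\in\sigma$ exactly when the image $\bar x\in\sigma/\tau$ is zero.

We claim that $\theta_\tau$ is admissible at each $x\in\sigma^\circ$, for $\sigma\supset\tau$. If $\bar x=0$, then $d(\sigma)=k$ and $\theta_\tau$ vanishes on $\operatorname{St}(\sigma)$. Otherwise let $\rho$ be the cell of $\sigma/\tau$ carrying $\bar x$. It has level $d(\sigma)-k$, so a neighbourhood of $x$ in $\operatorname{St}(\sigma)$ maps into $\operatorname{St}(\rho)$.

Lift $\bar q\in\rho^\circ$ to $q\in\sigma^\circ$, and lift $\bar p\in\rho$ to $p\in\sigma$. By (2.1), the pull-back of $M_{\bar q}-M_{\bar q+\bar p}$ agrees near $x$ with
$$\lim_{t\to\infty}\big(M_{q+tp_0}-M_{q+p+tp_0}\big)\in\mathcal A_\sigma\qquad(p_0\in\tau^\circ).$$
So every element of $\mathcal A_\rho$ pulls back to the germ of an element of $\mathcal A_\sigma$. This proves the claim.

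A continuous function that has a local linear upper support at every interior point of a convex set is concave. Hence $\theta_\tau$ is concave on $\sigma$. As a function on $\sigma/\tau$ it is strictly concave, because it is so on each cell.

The functions of Lemma 2.3 also glue, to a function $s_\tau$ on the same union of cones. It is admissible at $x\in\sigma^\circ$: it is concave, and by (2.1) its differential at $x$ on the cones of $\operatorname{St}(\sigma)$ is
$$\frac{s_\tau(x)}k\lim_{t\to\infty}(M_x-M_{x+tp_0}).$$

For constants $\beta,\eta>0$, consider
$$\Big(\sqrt{\beta s_\tau}+\sqrt{\theta_\tau/\eta}\Big)^2.\tag{4.2}$$
The function $(\sqrt u+\sqrt v)^2$ is homogeneous, strictly increasing and strictly concave. So (4.2) is concave, and it is admissible at $x\in\sigma^\circ$ when $\theta_\tau(x)>0$. When $\theta_\tau(x)=0$, it equals $\beta s_\tau$ on $\operatorname{St}(\sigma)$ and is again admissible.

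The function (4.2) is strictly concave. Otherwise it is linear on the cone spanned by two nonproportional points $x,x'$ in the interior of some $\sigma\supset\tau$. Then $s_\tau$ and $\theta_\tau$ are linear and proportional on that cone. After rescaling $x'$, both are constant on $[x,x']$. Strict concavity of $\theta_\tau$ gives $\bar x=\bar x'$. Thus $P_\sigma=s_\tau^kR_{\sigma,\tau}$ is constant on $[x,x']$, contrary to Lemma 2.1(a).

**Step 2: regions.** For $t>0$, let $\tau_t(x)$ be the face spanned by the $\mathbf e_i$ with $y_i\ge t$. Define
$$\lambda_k(x)=\sup\{t:d(\tau_t(x))\ge k\},$$
with $\sup\emptyset=0$. These functions are continuous and homogeneous, and
$$\max_i y_i=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_{d+1}=0.$$

On the open set $\{\lambda_{k+1}<\lambda_k\}$, the faces $\tau_t(x)$ with $\lambda_{k+1}<t\le\lambda_k$ are nested and have level $k$. They therefore define functions $s_k$ and $\theta_k$ on this set, which are locally equal to $s_\tau$ and $\theta_\tau$ for a fixed $\tau$.

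There is a constant $c\ge1$ such that, for every $k$,
$$c^{-1}\lambda_{k+1}\le\theta_k\le c\lambda_{k+1}.\tag{4.3}$$
Indeed, only coordinates $y_i\le\lambda_{k+1}$ contribute to $\bar x$. If $\lambda_{k+1}>0$, then some coordinate equal to $\lambda_{k+1}$ has $\bar{\mathbf e}_i\neq0$.

Put $\eta_k=(16c^2)^{-k}$ for $k\ge0$, and
$$O_k=\{\lambda_k>\eta_{k-1}/(4c),\ \ \lambda_{k+1}<2c\eta_k\}\qquad(1\le k\le d).$$
The closure of $O_k$ lies in $\{\lambda_{k+1}<\lambda_k\}$.

On $\overline O_k$, we have $s_k\to\infty$ as $\lambda_1\to\infty$. To see this, take $\tau=\tau_{\lambda_k}(x)$, and let $x_\tau$ be the part of $x$ in $\tau$. Concavity gives $s_k(x)\ge P_\tau(x_\tau)^{1/k}$. All coordinates of $x_\tau$ are bounded below and the largest is $\lambda_1$, so Lemma 2.1(c) applies.

Now choose positive constants $\beta_d,r_d,\beta_{d-1},r_{d-1},\dots$ in this order, so that on $\overline O_k$,
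$$\beta_ks_k\ge\tfrac14\ \Longrightarrow\ \lambda_1\ge\max(2,r_{k+1},\dots,r_d),\qquad\quad\lambda_1\ge r_k\ \Longrightarrow\ \beta_ks_k>1.\tag{4.4}$$
The first implication holds for small $\beta_k$, because $s_k=O(\lambda_1)$. Let $h_k$ be the function (4.2) formed with $\beta_k$ and $\eta_k$.

**Step 3: gluing.** Consider the closed set
$$K=\{x:\ \lambda_1(x)\ge1,\ \text{and }h_k(x)\ge1\text{ whenever }x\in O_k\}.$$
Let $x\in K$, and let $j\ge1$ be least with $\lambda_{j+1}(x)\le\eta_j/(4c)$. Then $x\in O_j$, and $\theta_j(x)/\eta_j\le\frac14$ by (4.3). Since $h_j(x)\geq 1$, we get $\beta_js_j(x)\ge\frac14$. By (4.4), $\lambda_1(x)\ge2$, and $\lambda_1(x)\ge r_k$ for all $k>j$.

Suppose also that $x\in\partial O_k$. Then $h_k(x)>1$, in each of the two possible cases:

* If $\lambda_{k+1}(x)=2c\eta_k$, this follows from (4.3).
* If $\lambda_k(x)=\eta_{k-1}/(4c)$, then $k>j$, and it follows from (4.4).

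So near any of its points $x$, the set $K$ is defined by $\min_{k\in I(x)}h_k\ge1$, where $I(x)=\{k:x\in O_k\}$ is nonempty. Also, $K$ contains every point with $\lambda_1$ large. It follows that $K$ meets each ray in a closed half-line not containing $0$.

Let $h$ be the homogeneous function with $K=\{h\ge1\}$. Near a point $x$ with $h(x)=1$, it equals $\min_{k\in I(x)}h_k$. Continuity, admissibility and strict concavity are local properties preserved by finite minima. ∎

### Proof of Theorem 4.1

Take $h$ as in Proposition 4.2, and let $\mathbb S=\{h=1\}$, a compact set. We raise $h$ slightly on the smaller cones and then take a polyhedral approximation.

**Constants.** Put $\epsilon_0=1$. Given $\epsilon_j$, use uniform continuity to choose $\delta_j>0$ with the following property. If $x''$ is obtained from $x\in\mathbb S$ by replacing some coordinates that are at most $\delta_j$ by zero, then
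$$(1+\epsilon_j/2)\,h(x'')>1+\epsilon_j/4.$$
By strict concavity, choose $0<\epsilon_{j+1}<\epsilon_j/4$ so that the following holds. If $x,x'\in\mathbb S$ lie in one cone and $h(\frac{x+x'}2)\le1+\epsilon_{j+1}$, then their coordinates differ by at most $\delta_j$. These choices imply:

> $(*)$ Let $m\ge h$ be linear on a cone, with $m\ge(1+\epsilon_j/2)h$ on a $j$-dimensional face $\rho_0$. Let $x,x'\in\mathbb S$ be points of the cone with $m(x),m(x')\le1+\epsilon_{j+1}$. Then some $\mathbf e_i\notin\rho_0$ has $y_i(x)>\delta_j$ and $y_i(x')>0$.

Indeed, if all coordinates of $x$ outside $\rho_0$ were at most $\delta_j$, deleting them would give $m(x)\ge m(x'')>1+\epsilon_j/4$. The assertion about $x'$ follows because $h(\frac{x+x'}2)\le m(\frac{x+x'}2)$.

**The approximations.** Put $t(x)=1+\epsilon_j$ when the carrier of $x$ has dimension $j$. Choose rational simplicial subdivisions of $\mathcal T$, indexed by $\nu$, with mesh tending to zero. On each ray of the $\nu$-th subdivision, choose a rational *sample point* $v$ with
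$$1\le t(v)h(v)\le1+1/\nu.$$
Define a homogeneous function $\phi_\nu$ by
$$\{\phi_\nu\ge1\}\cap\sigma=\operatorname{conv}\{\text{sample points in }\sigma\}+\sigma .$$
This is compatible with faces, and $\phi_\nu$ is concave and rational piecewise linear. On each $j$-dimensional cone,
$$\phi_\nu\ge(1+\epsilon_j-o(1))\,h.\tag{4.5}$$

A linear form $m$ on $\sigma$ dominates $\phi_\nu$ exactly when $m(v)\ge1$ for all sample points in $\sigma$. The contact cone $\{m=\phi_\nu\}$ is then spanned by the sample points with $m(v)=1$. These contact cones are the cones of linearity. It is therefore enough to prove the following for large $\nu$.

*Claim.* If $m_\nu\ge\phi_\nu$ is linear on $\sigma$ and has contact in $\sigma^\circ$, then it extends to a function $M$ of the form (4.1) with $M(v)>1$ for every sample point $v\in\operatorname{St}(\sigma)\setminus\sigma$.

Suppose that there is a sequence of counterexamples $m_\nu$ on a fixed cone $\sigma$ of dimension $n$. Write $\hat v=v/h(v)$.

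**Compactness.** A contact sample point satisfies $m_\nu(\hat v)\le t(v)$. The carriers of two such points are comparable; otherwise $(*)$, applied to their intersection, gives a contradiction. Together these carriers span $\sigma$, so one of them is $\sigma$.

We thus obtain $q_\nu\in\mathbb S\cap\sigma^\circ$ with $m_\nu(q_\nu)\le1+\epsilon_n$. Applying $(*)$ to each facet shows that every coordinate of $q_\nu$ exceeds $\delta_{n-1}$. Since $m_\nu\ge0$, the forms $m_\nu$ are bounded. Pass to a subsequence with $q_\nu\to q\in\sigma^\circ$ and $m_\nu\to m$. By (4.5), $m\ge(1+\epsilon_n)h$ on $\sigma$, with equality at $q$.

**Extension.** For $x\in\sigma^\circ$, choose $L_x\in\mathcal A_\sigma$ supporting $h$ at $x$. By concavity, $L_x\ge h$ on all of $\operatorname{St}(\sigma)$. Since $L_x\ge0$ and $L_x(x)=h(x)$, we have $L_x(q)\le1+\epsilon_n/4$ for $x$ in a small neighbourhood $O$ of $q$.

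The form $m$ is interior to the convex cone generated by the $L_x|_\sigma$ with $x\in O$. Otherwise there is a nonzero $w\in A_\sigma$ with $L_x(w)\ge0\ge m(w)$ for all $x\in O$. For $x=q+\delta w$ with $\delta>0$ small, we get
$$h(q)\le L_x(q)\le L_x(x)=h(x)\le\frac{m(x)}{1+\epsilon_n}\le\frac{m(q)}{1+\epsilon_n}=h(q).$$
So $h$ is constant on $[q,x]$, which contradicts strict concavity.

Consequently, for a small $\epsilon>0$ and all large $\nu$, the form $m_\nu$ is the restriction of a finite sum
$$M=\epsilon M_q+\sum_ac_aL_{x_a},\qquad c_a\ge0,\quad x_a\in O.$$
Evaluating at $q$ gives $\sum c_a\ge1+\epsilon_n/2$. Hence $M\ge(1+\epsilon_n/2)h$ on $\operatorname{St}(\sigma)$.

Let $v\in\operatorname{St}(\sigma)\setminus\sigma$ be a sample point with carrier $\rho$, and suppose $M(v)\le1$. Then $M(\hat v)\le t(v)$.

* If $\rho\supsetneq\sigma$, this contradicts $t(v)<1+\epsilon_n/2$.
* If $\rho$ and $\sigma$ are incomparable, it contradicts $(*)$ applied to $q_\nu$, $\hat v$ and the face $\rho\cap\sigma$.

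So $m_\nu$ is not a counterexample. This proves the claim and the theorem. ∎

## 5. The completed period image

From now on $\mathfrak g$ is the Lie algebra of $\operatorname{Aut}(V,Q)$. All flat frames are taken in the given $\Gamma$-orbit of frames.

### 5.1. The choice of $\Sigma$ and $X$

Cover $X_0$ by finitely many small coordinate polydiscs. On the $\alpha$-th polydisc, fix a lift $\exp(\sum z_jN_j)\psi_\alpha$ of the period map, where $t_j=e^{2\pi iz_j}$ are the boundary coordinates. Let $\sigma_\alpha$ be the cone spanned by these $N_j$.

Let $\mathfrak S\subset D$ be the union of the images of the strips $0\le\operatorname{Re}z_j\le1$. By [BKT, Theorem 1.5], it lies in finitely many Siegel sets. A bounded neighbourhood of a Siegel set lies in a Siegel set. By the Siegel property, the set
$$G_0=\{g\in\operatorname{Aut}(V,Q):\operatorname{dist}(g\mathfrak S,\mathfrak S)<1\}$$
is therefore finite.

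Consider the diagram consisting of:

* the cones $\sigma_\alpha$;
* their subcones spanned by subsets of the $N_j$, and the cells of any prescribed subdivisions, with the inclusion arrows;
* the cones $\sigma_\alpha\cap g\sigma_\beta$ for $g\in G_0$, with their arrows to $\sigma_\alpha$ and $\sigma_\beta$.

Let $\mathcal T$ be its Hodge complex, and take $\phi$ and $\Sigma$ from Theorem 4.1. On overlaps of polydiscs, the frames given by the strips differ by elements of $G_0$. So every monodromy cone of $X_0$ has a well-defined map to $\mathcal T$, and it inherits both subdivisions $\mathcal T$ and $\Sigma$.

Any finite rational subdivision of the cone complex of $X_0$ is refined by successive blow-ups of closed strata. Choose such a blow-up $X\to X_0$ so that each of its monodromy cones lies in a cell of $\Sigma$. For $x\in X$, let $\kappa_x$ be the smallest such cell. Then $\Psi(x)$ is the class of $(\kappa_x,\exp(\mathbb C\kappa_x)F_x)$. For $x'$ near $x$, the cell $\kappa_{x'}$ is a face of $\kappa_x$.

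For a cell $\kappa$, the group $L_\kappa=\{a\in A_\kappa:e^a\in\Gamma\}$ is a lattice in $A_\kappa$. Rescale $\phi$ so that it is integral on all these lattices. Let $n_j\in\mathcal T$ be the image of the monodromy logarithm of $Z_j$, and put $a_j=\phi(n_j)$.

**Lemma 5.1.** *Let $(\kappa,\mathcal Z)$ and $(\kappa',\mathcal Z')$ represent $\Psi(x)$ and $\Psi(x')$ in some frames. Suppose that $\kappa^\circ\cap\kappa'^\circ\ne\emptyset$ and $\mathcal Z\cap\mathcal Z'\ne\emptyset$. Then the two pairs are equal, and the two maps $\kappa\to\mathcal T$ agree.*

*Proof.* Choose a rational $N\in\kappa^\circ\cap\kappa'^\circ$ and a point $F\in\mathcal Z\cap\mathcal Z'$. Let $x_0\in X_0$ be the image of $x$, lying in the $\alpha$-th polydisc. For some $\gamma\in\Gamma$, the cone $\gamma^{-1}\kappa$ is a cell of $\sigma_\alpha$, and
$$\gamma^{-1}N=\sum_{t_j(x_0)=0}b_jN_j,\qquad\gamma^{-1}F=\exp\Big(\sum c_jN_j\Big)\psi_\alpha(x_0).$$
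Here the $b_j$ are positive rational numbers, and $e^{2\pi ic_j}=t_j(x_0)$ whenever $t_j(x_0)\neq0$. Changing $\gamma$ by a local monodromy, we may assume $0\le\operatorname{Re}c_j\le1$.

Apply the nilpotent orbit theorem along the path $z_j=c_j+iyb_j$, keeping the other coordinates fixed. It gives $\operatorname{dist}(e^{iyN}F,\gamma\mathfrak S)\to0$ as $y\to\infty$. The same argument for $x'$ gives an index $\beta$ and an element $\gamma'$. Hence $g=\gamma^{-1}\gamma'$ lies in $G_0$.

The cone $\sigma_\alpha\cap g\sigma_\beta$ is a common subfan of $\sigma_\alpha$ and $g\sigma_\beta$, and it contains $\gamma^{-1}N$. Both $\gamma^{-1}\kappa$ and $\gamma^{-1}\kappa'$ are its cell carrying this point. ∎

### 5.2. Charts

We use a semicontinuity remark. For a mixed Hodge structure $(W,F)$, the sum $\sum_p\dim(F^p\cap W_k)$, taken over a fixed large range of $p$, depends only on $W$. Each term is upper semicontinuous in $F$. This gives:

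> $(**)$ Let $F_n\to F$. Suppose that $F$, and some $W$-preserving translate of each $F_n$, form mixed Hodge structures with $W$. Then $\dim(F_n^p\cap W_k)=\dim(F^p\cap W_k)$ for large $n$. In particular, the induced filtrations on $\operatorname{Gr}^W$ converge.

For a cell $\kappa$, let $\mathcal N_\kappa$ be the set of $F\in\check D$ such that $(W(\kappa),F)$ is a mixed Hodge structure and $\kappa\subset F^{-1}\mathfrak g$. Fix $F\in\mathcal N_\kappa$, with Deligne splitting $\mathfrak g^{a,b}$, and put $\mathfrak n=\bigoplus_{a<0}\mathfrak g^{a,b}$.

Since $\kappa\subset\mathfrak g^{-1,-1}$, the space $\mathbb C\kappa$ has a complementary ideal $\mathfrak n'$ in $\mathfrak n$. The open cell $\Omega=\exp(\mathfrak n)F\subset\check D$ is thus identified with $\mathbb C\kappa\times\mathfrak n'$, by $(a,b)\mapsto e^ae^bF$. It contains every filtration in $\check D$ that induces the same filtration as $F$ on $\operatorname{Gr}^{W(\kappa)}$.

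**Lemma 5.2.**

(a) *The relation $F'\in\exp(\mathbb C\kappa)F$ is closed and locally analytic in $\mathcal N_\kappa\times\mathcal N_\kappa$.*

(b) *The stabilizer in $\Gamma$ of a nilpotent orbit $(\kappa,\mathcal Z)$ is $\exp L_\kappa$.*

*Proof.* (a) By $(**)$, the two members of a pair in the closure of the relation induce the same graded filtration. They therefore lie in one cell $\Omega$. There the relation is equality of the $\mathfrak n'$-coordinates.

(b) An element $\gamma$ of the stabilizer permutes the primitive generators of $\kappa$, so it fixes their sum. It then acts on $\operatorname{Gr}^{W(\kappa)}V$ by an automorphism of polarized integral Hodge structures, which has finite order. By neatness, $\gamma$ acts trivially on $\operatorname{Gr}^{W(\kappa)}V$ and on $\kappa$. For $F\in\mathcal Z$, the image of $\log\gamma$ in $W_{-1}\mathfrak g/A_\kappa$ is a real element of $F^0$. It vanishes because all weights are negative. ∎

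Fix $w\in\overline\wp_\Sigma$, a representative $(\kappa,\mathcal Z)$, and $F\in\mathcal Z$. Let $T_\kappa$ be the affine toric variety with torus $\mathbb C\kappa/L_\kappa$ and cone $\kappa$. Put
$$\mathcal E=T_\kappa\times\mathfrak n'.$$
Its points are the pairs $(\kappa',\exp(\mathbb C\kappa')F')$, where $\kappa'$ is a face of $\kappa$ and $F'\in\Omega$, taken modulo $\exp L_\kappa$.

Let $x\in\Psi^{-1}(w)$. Choose a frame near $x$ in which $\Psi(x)$ is represented by $(\kappa,\mathcal Z)$. The period map is then $\exp(\sum z_jN_j)e^{a(t)}e^{b(t)}F$, with $a$ and $b$ holomorphic. An integral character $\chi\ge0$ on $\kappa$ pulls back to
$$e^{2\pi i\chi(a(t))}\prod_jt_j^{\chi(N_j)}.\tag{5.1}$$
So the period map extends to a holomorphic germ $f_x:(X,x)\to\mathcal E$ lifting $\Psi$. By Lemma 5.2(b), this germ does not depend on the choice of frame.

**Proposition 5.3.** *The relation $R=\{(x,x'):\Psi(x)=\Psi(x')\}$ is Zariski closed in $X\times X$. Near each of its points $(x,x')$, it is given by the equation $f_x=f_{x'}$.*

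*Proof.* We first show that $R$ is constructible. Let $S$ be a stratum of $X$, with cell $\kappa$, lying over a stratum $S_0$ of $X_0$. Let $\mathcal B\to S_0$ be the product of the punctured normal bundles of the divisors containing $S_0$. Then $S$ is the quotient of $\mathcal B$ by a subtorus.

The limit mixed Hodge structures $F_b$, for $b\in\mathcal B$, form an admissible variation [CKS, Ka]. We polarize its graded pieces using the sum of the primitive generators of $\kappa$. The action of $\exp(\mathbb C\kappa)$ on $F_b$ is induced by a subtorus $T'$ acting on $\mathcal B$.

Take a second stratum $S'$, with $\kappa'$ and $\mathcal B'$. Consider the triples $(b,b',\gamma)$, where $\gamma$ is an isomorphism between the integral mixed Hodge structures at $b'$ and $b$ that respects the $\Gamma$-frames and carries $\kappa'$ to $\kappa$. These $\gamma$ are Hodge classes of fixed graded norm in the Hom variation, subject to locally constant conditions.

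The locus of Hodge classes of fixed graded norm in an admissible variation is an algebraic variety. This follows from [CDK, Theorem 1.1] for $\operatorname{Gr}^W_0$, together with [BPS, Theorem 1 and its proof]. Hence the triples form an algebraic variety $\mathcal H$. The set $R\cap(S\times S')$ is the image of $T'\times\mathcal H$, so it is constructible.

By curve selection, it now suffices to consider holomorphic arcs $c,c'$, centred at $x,x'$, with $\Psi\circ c=\Psi\circ c'$ on the punctured disc. We must show that $\Psi(x)=\Psi(x')$ and $f_x\circ c=f_{x'}\circ c'$.

Shrink the disc so that each punctured arc lies in a stratum, and put $t=e^{2\pi iz}$. In a frame near $x$, the point $\Psi(c(t))$ is represented by
$$\big(\kappa,\ \exp(\mathbb C\kappa)e^{zN}\psi(t)\big).$$
Here $\kappa$ is a face of $\kappa_x$, the element $N\in\kappa_x^\circ$ satisfies $e^N\in\Gamma$, and $\psi$ is holomorphic at $0$. The pair $(\kappa_x,\exp(\mathbb C\kappa_x)\psi(0))$ represents $\Psi(x)$. Use primes for the same data for $c'$.

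Since $\Gamma$ is countable, we can change the second frame so that the two representatives agree for uncountably many $z$. Then $\kappa=\kappa'$, and by Lemma 5.2(a) the representatives agree for all $z$.

Comparing $z$ with $z+1$ and using Lemma 5.2(b) gives $N'-N\in A_\kappa$. We add suitable elements of $\kappa$ to $N$ and $N'$, which does not change the representatives, and so arrange that
$$N=N'\in\kappa_x^\circ\cap\kappa_{x'}^\circ.$$
Then $\psi'(t)\in\exp(\mathbb C\kappa)\psi(t)$ for $t\ne0$.

For $y$ large, $e^{iyN}\psi(0)$ and $e^{iyN}\psi'(0)$ lie in $\mathcal N_\kappa$. By $(**)$, so do $e^{iyN}\psi(t)$ and $e^{iyN}\psi'(t)$ for small $t$. Lemma 5.2(a) now gives $\psi'(0)\in\exp(\mathbb C\kappa)\psi(0)$.

By Lemma 5.1, our two frames give the same representative of $\Psi(x)$ and $\Psi(x')$. They can therefore be used to compute $f_x$ and $f_{x'}$, and we obtain $f_x\circ c=f_{x'}\circ c'$. ∎

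### 5.3. Proof of Theorem A(1) and (2)

Since $R$ is closed, $\overline\wp_\Sigma=X/R$ is compact Hausdorff. By Proposition 5.3, the germs $f_x$ along the compact fibre $\Psi^{-1}(w)$ glue to a map $f:B\to\mathcal E$ on a neighbourhood $B$ of that fibre. If $B$ is small and saturated, $f$ has the same fibres as $\Psi|_B$.

After shrinking, $f$ is a proper map to an open subset of $\mathcal E$. By Remmert's theorem, $f(B)$ is an analytic subset of that open set. It is homeomorphic to $\Psi(B)$, and we take it, with its reduced structure, as a chart.

Let $w'\in\Psi(B)$ correspond to a face $\kappa'$. We have $L_{\kappa'}=L_\kappa\cap A_{\kappa'}$. So near the points representing $w'$, both $\mathcal E$ and the corresponding space for $w'$ are isomorphic to the product of $T_{\kappa'}$ with a transversal to the $\exp(\mathbb C\kappa')$-orbit. These identifications commute with the maps $f$, so the charts are compatible.

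For $\kappa=0$ the spaces $\mathcal E$ give local charts of $\Gamma\backslash D$. The period map is proper on $\{x:\kappa_x=0\}$ by [Gr, §9], so the image of this set is $\wp$. This proves (1).

The Griffiths bundle on $\Omega$ is $\exp(\mathbb C\kappa)$-equivariant. It descends to $\mathfrak n'$ and pulls back to $\mathcal E$. The resulting bundles glue to $\overline\Lambda$, and $\Psi^*\overline\Lambda=\Lambda$ by the definition of the canonical extension.

By Lemma 5.1, $\phi|_\kappa$ does not depend on the point of $\Psi^{-1}(w)$. It is a character of $T_\kappa$ whose zero set is the toric boundary. On overlapping charts these characters differ by units, so they define a Cartier divisor $\overline Z$. By (5.1), $\Psi^*\overline Z=\sum a_jZ_j$. ∎

## 6. Ampleness

### 6.1. The limit variation on a subvariety

Let $\iota:S\to X$ be a morphism from a smooth connected projective variety. Let $\kappa\in\Sigma$ be the cell at its generic point, let $\sigma\in\mathcal T$ be the cone with $\kappa^\circ\subset\sigma^\circ$, and put $W=W(\sigma)$.

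Choose a nonzero rational section of each $\iota^*\mathcal O(Z_j)$, taking the canonical section when $\iota(S)\not\subset Z_j$. In local coordinates these sections are meromorphic functions $v_j$. On the complement $S^\circ$ of their divisors, the limit mixed Hodge structures form a variation with weight filtration $W$. Near any point of $S$, its period map is
$$F(s)=\exp\Big(\sum_j\frac{\log v_j(s)}{2\pi i}N_j\Big)\psi(\iota(s)),\tag{6.1}$$
with $\psi$ holomorphic. Its monodromy lies in $\Gamma$ and centralizes $\sigma$.

By (6.1) and $(**)$, $\iota^*\Lambda$ is the extended Griffiths bundle of the graded variation. Pure period maps are algebraic maps to their images, and the extended Griffiths bundle is nef and big on a log resolution of the image [BBT, Theorem 1.1 and §6]. So after replacing $S$ by a generically finite cover, we have
$$\iota^*\Lambda=\pi^*\Lambda_B.\tag{6.2}$$
Here $\pi:S\to B$ is a surjection onto a smooth projective variety, $\Lambda_B$ is nef and big, and the graded variation is generically pulled back from $B$. In particular, $\Lambda$ is nef.

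**Assume until the end of §6.2 that $\iota^*\Lambda\equiv0$.** Then $B$ is a point, so the graded variation is locally constant. Its monodromy is finite, and hence trivial by neatness. If $\sigma=0$, then $\Psi\circ\iota$ is constant with value in $\wp$. We therefore assume $\sigma\ne0$.

At any point of $S$, a positive combination of the local $N_j$ is a monodromy logarithm of (6.1), up to an element of $\kappa$. It therefore acts trivially on $\operatorname{Gr}^W$. Hodge cones contain no lines, so each $N_j$ acts trivially. By Lemma 2.2,
$$n_j\in\operatorname{St}(\sigma)\quad\text{whenever }Z_j\text{ meets }\iota(S).$$
For a function $M$ on $\operatorname{St}(\sigma)$, put $Z_M=\sum M(n_j)\,\iota^*Z_j$, summed over these $j$.

Fix $s_0\in S^\circ$, and use the Deligne splitting of $F(s_0)$. On the universal cover of $S^\circ$ we can write, uniquely,
$$F(s)=e^{u(s)}F(s_0),\qquad u(s)\in\bigoplus_{a<0,\ a+b<0}\mathfrak g^{a,b}.$$
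The element $u$ commutes with $\sigma$. Indeed, for $N\in\sigma$, the difference $e^{-u}Ne^u-N$ lies both in $F^{-1}\mathfrak g$ and in $\bigoplus_{a\le-2}\mathfrak g^{a,b}$.

Let $u_k$ be the component of $u$ of weight $-k$. By horizontality, $u_1\in\mathfrak g^{-1,0}$. By (6.1), $u_1$ extends locally holomorphically over $S$. It defines a holomorphic map to a compact complex torus,
$$\alpha:S\to\operatorname{Gr}^W_{-1}\mathfrak g_{\mathbb C}\big/(F^0+\text{integral lattice}).$$
For $q\in\sigma^\circ$, put
$$\omega_q=2i\,\partial\bar\partial|u_1|_q^2.$$
This is a smooth, closed, semipositive form on $S$. It is positive wherever $d\alpha$ is injective.

**Lemma 6.1.** *The class of $-Z_{M_q}$ is $[\omega_q]$. For every $M\in\mathcal A_\sigma$, the class $-Z_M$ is nef.*

*Proof.* We work modulo $W_{-3}\mathfrak g$. The mixed Hodge structure $W_{-1}\mathfrak g/W_{-3}\mathfrak g$ is split over $\mathbb R$, and the Campbell–Hausdorff formula gives
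$$e^uF(s_0)=e^{u_1+\bar u_1}\,e^{w}F(s_0),\qquad w=u_2+\tfrac12[u_1,\bar u_1].$$
The first factor is real. Multiplying on the left by a real element of $\exp W_{-1}\mathfrak g$ changes $w$ by a real element, modulo $F^0$. So $\operatorname{Im}w^{-1,-1}$ is single-valued on $S^\circ$.

By Lemma 2.1(a), the function
$$\ell=M_q(\operatorname{Im}w^{-1,-1})=\operatorname{Im}M_q(u^{-1,-1})-|u_1|_q^2$$
is single-valued. By (6.1), $\ell+\frac1{2\pi}\sum M_q(n_j)\log|v_j|$ is locally smooth on $S$. The Poincaré–Lelong formula gives the identity of currents
$$2i\,\partial\bar\partial\ell=-\sum_jM_q(n_j)[\operatorname{div}v_j]-\omega_q.$$
This proves the first assertion.

By Lemma 2.1(b), $\omega_q-\omega_{q+p}$ is semipositive for $p\in\sigma$. The second assertion follows by taking sums and limits. ∎

Take $M$ from Theorem 4.1 for the cell $\kappa$, and put $H=-\iota^*\sum a_jZ_j$. Then
$$H\equiv\Theta+E,\qquad\Theta=-Z_M=\epsilon[\omega_q]+(\text{nef}),\qquad E=\sum_j\big(M(n_j)-\phi(n_j)\big)\iota^*Z_j.\tag{6.3}$$
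If $\iota(S)\subset Z_j$, then $n_j\in\kappa$, so the corresponding coefficient of $E$ is zero. Thus $E$ is an effective real divisor, with support $\{s:\kappa_{\iota(s)}\ne\kappa\}$. Applying (6.3) to the normalization of each curve in $S$ shows that $H$ is nef.

### 6.2. Strict positivity

**Lemma 6.2.** *If $S$ is a curve, $E=0$ and $\alpha$ is constant, then $\Psi\circ\iota$ is constant.*

*Proof.* Let $\mathfrak u$ be the centralizer of $\kappa$ in $W_{-1}\mathfrak g$, divided by $A_\kappa$. It is a nilpotent Lie algebra with a real mixed Hodge structure. We show by induction on $k$ that the images of $u(s)$ and of all monodromy logarithms $\log\gamma$ lie in $W_{-k}\mathfrak u$. This is clear for $k=1$.

Assume it for $k$, and put $G=\operatorname{Gr}^W_{-k}\mathfrak u$. The class of $u$ in $G_{\mathbb C}/F^0$ changes under monodromy by the classes of the real elements $\log\gamma$. Since $E=0$, all $N_j$ in (6.1) lie in $\kappa$. So $du$ defines a holomorphic one-form on the compact curve $S$. By horizontality it takes values in $F^{-1}G/F^0G$.

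For $k=1$, this form vanishes by hypothesis. For $k\ge2$, its periods come from $G_{\mathbb R}\cap F^{-1}$. That space is the real part of $G^{-1,-1}$, and is zero if $k>2$. A holomorphic one-form on a compact curve with real periods vanishes, so the form is again zero.

Hence $u$ has zero image in $G$, and each $\log\gamma$ has image in $G_{\mathbb R}\cap F^0=0$. This completes the induction. We conclude that $u(s)\in\mathbb C\kappa$ for all $s$. ∎

**Lemma 6.3.** *If $\iota^*\Lambda\equiv0$ and $\mu=\Psi\circ\iota$ is generically finite onto its image, then $H$ is nef and $H^{\dim S}>0$.*

*Proof.* We have shown that $H$ is nef. We use induction on $e=\dim S$, the case $e=0$ being trivial. Since $H$ and $\Theta$ are nef and $E$ is effective, (6.3) gives
$$H^e\ \ge\ H^{e-1}\cdot E+\epsilon^e\int_S\omega_q^e .$$

Suppose $E\ne0$. Its support is the preimage of the subset of $\mu(S)$ where the cone has dimension greater than $\dim\kappa$. In a chart $\mathcal E$, each local branch of $\mu(S)$ lies in the closure of the toric stratum containing its general point. On that branch, the subset in question is the zero set of one character. So it has pure codimension one in $\mu(S)$. Some component of $E$ is therefore generically finite onto its image. By induction, $H^{e-1}\cdot E>0$.

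Suppose $E=0$. If $\alpha$ were not generically finite, it would contract a curve through a general point of $S$. By Lemma 6.2, $\mu$ would contract that curve too, which is impossible. So $\int_S\omega_q^e>0$. ∎

### 6.3. Proof of Theorem A(3)

The space $\overline\wp_\Sigma$ is the image of a projective variety. It is therefore Moishezon, and hence a proper algebraic space [Ar]. On such a space, a line bundle is ample if its top self-intersection on every irreducible subspace is positive [Ko, Theorem 3.11].

Put $L_m=m\overline\Lambda-\overline Z$. We prove by Noetherian induction that, for each reduced closed subspace $T$, the restriction $L_m|_T$ is ample for all large $m$. We may assume that $T$ is irreducible and has positive dimension.

Choose $\iota:S\to X$ so that $\mu=\Psi\circ\iota$ maps $S$ generically finitely onto $T$ and (6.2) holds. By Lemma 6.3, $-\mu^*\overline Z$ is big on each component of a general fibre of $\pi$. Since $\Lambda_B$ is big, the class
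$$\mu^*L_{m_0}=m_0\pi^*\Lambda_B-\mu^*\overline Z$$
is big for some $m_0$. Write it as an ample $\mathbb Q$-divisor plus an effective $\mathbb Q$-divisor $E'$. Because $\Lambda$ is nef, $\mu^*L_m-E'$ is ample for every $m\ge m_0$.

Let $T_1\subsetneq T$ be the union of $\mu(E')$ and the locus over which $\mu$ is not finite. For $m\ge m_0$, the bundle $L_m$ is big on every irreducible subspace of $T$ not contained in $T_1$. By induction, $L_m|_{T_1}$ is ample for large $m$.

For such $m$, the bundle $L_m$ is big on every irreducible subspace of $T$. In particular it is positive on curves, so it is nef. All its top self-intersections are therefore positive, and $L_m|_T$ is ample. ∎

## 7. The corollaries

*Proof of Corollary B.* The map $\overline Y\to\overline\wp_\Sigma$ is finite, so $L_m$ pulls back to an ample bundle on $\overline Y$. This gives the first assertion.

By [BFMT], $\Lambda$ is semiample; this is our only use of that paper. We obtain a birational morphism $b$ from $\overline Y$ to $\operatorname{Proj}\bigoplus_kH^0(X,k\Lambda)$. The pull-back of $-\overline Z$ to $\overline Y$ is $b$-ample. Hence $\overline Y$ is the blow-up of the ideal $b_*\mathcal O_{\overline Y}(-k\overline Z)$, for $k$ sufficiently divisible. ∎

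*Proof of Corollary C.* The tangent space of the bundle $\mathcal B$ in Proposition 5.3 is the logarithmic tangent space of $X_0$. So the hypothesis says that $b\mapsto F_b$ is an immersion.

A curve contracted by $\Psi$ lifts locally to $\mathcal B$. After correcting the lift by the torus $T'$, the filtration $F_b$ is constant along it. The curve therefore maps to a point of $X_0$.

Since $X\to X_0$ is a composition of blow-ups of strata, there is an effective boundary divisor $Z'$ with $-Z'$ ample over $X_0$. By the previous paragraph, $-Z'$ is $\Psi$-ample. Choose $m_0$ with $L_{m_0}$ ample. Then
$$k\Big(m_0\Lambda-\sum a_jZ_j\Big)-Z'$$
is ample for large $k$. It remains ample after adding any nonnegative multiple of the nef bundle $\Lambda$. ∎

**Remark (non-neat monodromy).** If the monodromy group $\Gamma$ is not neat, pass to the Galois cover defined by a neat normal subgroup $\Gamma'$ of finite index, and choose its compactification equivariantly. Since $G_0$ was defined inside the full group $\operatorname{Aut}(V,Q)$, the Galois group preserves $\Sigma$. It therefore acts on $\overline\wp_\Sigma$ and on $\overline Y$, and the quotients are projective completions for the original variation.
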